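# Homeomorphism groups of manifolds are minimal except in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a connected topological manifold without boundary, or a connected Hilbert cube manifold. We prove that $\operatorname{Homeo}(M)$, with the compact-open topology, is a minimal topological group if and only if $\dim M\neq3$. In particular, the homeomorphism group of the Hilbert cube is minimal, which answers a question of Uspenskij. In dimension three, knots give rise to a strictly coarser metrizable group topology. We also prove automatic continuity for the homeomorphism groups of compact Hilbert cube manifolds. Consequently, the homeomorphism group of the Hilbert cube has exactly one separable Hausdorff group topology.

## 1. Introduction

A Hausdorff topological group is *minimal* if it admits no strictly coarser Hausdorff group topology. Let $Q$ be the Hilbert cube. A *$Q$-manifold* is a space locally homeomorphic to open subsets of $Q$; its dimension is $\infty$. All manifolds are separable, metrizable and of positive dimension. The group $\operatorname{Homeo}(M)$ carries the compact-open topology, which is a group topology [Ar].

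### Previous results

Gamarnik [Ga] proved that the homeomorphism groups of the Cantor set and of $[0,1]$ are minimal. Uspenskij [U] extended the first result to all $h$-homogeneous compacta and asked whether $\operatorname{Homeo}(Q)$ is minimal. Van Mill [vM] showed that the homeomorphism groups of the Menger continua are not minimal.

Dikranjan and Megrelishvili [DM, Question 4.28] asked which compact manifolds have a minimal homeomorphism group. Minimality holds in dimension one [GG]. It fails for compact manifolds of dimension at least two with non-empty boundary [Ga, CG].

The strongest previous result is due to de la Nuez González [N1, N2]. For a connected *smoothable* manifold $M$ without boundary, he proved that $\operatorname{Homeo}(M)$ is minimal if $\dim M\notin\{3,4\}$. He also proved that the compact-open topology on $\operatorname{Diff}(M)$ is minimal if $\dim M\ne3$. For homeomorphism groups, this left open dimensions three and four, non-smoothable manifolds, and the Hilbert cube.

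A topological group has *automatic continuity* if every homomorphism from it to a separable topological group is continuous. For $\operatorname{Homeo}(M)$ with $M$ a compact finite-dimensional manifold, this is due to Rosendal–Solecki [RS] in dimension one, Rosendal [R] in dimension two, and Mann [Ma] in general. To my knowledge it was not known for $Q$.

### New results

**Theorem A.** *Let $M$ be a connected topological manifold without boundary or a connected $Q$-manifold.*

1. *If $\dim M=3$, then $\operatorname{Homeo}(M)$ has a metrizable group topology strictly coarser than the compact-open topology. It remains strictly coarser on $\operatorname{Diff}(M)$.*
2. *If $\dim M\neq3$, then $\operatorname{Homeo}(M)$ is minimal. In particular, $\operatorname{Homeo}(Q)$ is minimal.*

Part (2) answers Uspenskij's question. Part (1) shows that the exclusion of dimension three in [N2] is necessary. Together with the known case of non-empty boundary, Theorem A answers the question of Dikranjan and Megrelishvili for all compact connected manifolds.

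**Theorem B.** *For every compact $Q$-manifold $M$, the group $\operatorname{Homeo}(M)$ has automatic continuity.*

**Corollary C.** *Let $M$ be a closed connected manifold or a compact connected $Q$-manifold. The compact-open topology is the only separable Hausdorff group topology on $\operatorname{Homeo}(M)$ if and only if $\dim M\ne3$.*

Indeed, by Theorem B and [Ma], the separable group topologies are exactly the group topologies contained in the compact-open topology.

The two parts of Theorem A have a common explanation. In any strictly coarser topology, some homeomorphisms close to the identity push points a long way along thin tubes. Outside dimension three these tubes can be straightened, and this leads to a contradiction. In dimension three they can be knotted all along their length. An embedded sphere can enter such a tube only through narrow necks, so a push along the tube hardly changes the sphere's width.

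### Notation and standard facts

Write $G=\operatorname{Homeo}(M)$ and $[a,b]=aba^{-1}b^{-1}$. For open $O\subset M$, let $G(O)$ be the group of homeomorphisms with compact support in $O$. Fix a compatible metric $d$ on $M$ and put
$$G_\varepsilon=\{g\in G: d(gx,x)\le\varepsilon\text{ for all }x\}.$$
Every compact-open neighbourhood of $1$ contains some $G_\varepsilon$.

If $O$ is connected, then $G(O)$ is transitive on $O$. It is 2-transitive if $2\le\dim M\le\infty$.

A closed set $Z\subset M$ is a *Z-set* if the identity of $M$ can be approximated by maps into $M\setminus Z$. A *Z-embedding* is an embedding onto a Z-set. We use three facts about $Q$-manifolds.

**(Q1) Z-set unknotting** [AC; Ch, §19]. If $e_0,e_1$ are homotopic Z-embeddings of a compactum in $M$, then $ge_0=e_1$ for some $g\in G$. For each $\varepsilon>0$ there is $\delta>0$ such that one can take $g\in G_\varepsilon$ whenever the tracks of the homotopy have diameter less than $\delta$.

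**(Q2) Stability** [AS]. $M$ is homeomorphic to $M\times Q$.

**(Q3) Fragmentation** [FV]. Let $M$ be compact and covered by open sets $U_1,U_2$. Let $\mathcal O$ be a neighbourhood of $1$ in $G$. Every $g$ sufficiently close to $1$ is a product $g_1g_2$, where $g_i$ is joined to $1$ by a path in $\mathcal O$ of homeomorphisms equal to the identity outside $U_i$.

Fact (Q3) is the usual consequence of the Černavskiĭ–Edwards–Kirby deformation principle, which is proved for $Q$-manifolds in [FV]. First deform $g$, inside $U_2$ only, to a homeomorphism $g_1$ that is the identity on a fixed neighbourhood of $M\setminus U_1$. Then deform $g_1$ to the identity relative to $M\setminus U_1$.

The next three sections are independent of one another.

## 2. Dimension three

Let $M$ be a 3-manifold. Give it a PL structure [Mo] and fix a PL chart $\mathbb R^3\subset M$.

### 2.1. Width

We use a version of Alexandrov's width. For a continuous map $f:K\to\mathbb R^3$ on a compactum, put
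$$w(f)=\inf\|f-\psi\pi\|_\infty .$$
The infimum is over all finite trees $Y$ and all continuous maps $\pi:K\to Y$ and $\psi:Y\to\mathbb R^3$. Width does not increase under restriction, and
$$|w(f)-w(f')|\le\|f-f'\|_\infty. \tag{1}$$

Constant maps have width $0$. A homeomorphism $f$ onto the unit sphere has width at least $1$. Otherwise $f$ would be homotopic in $\mathbb R^3\setminus\{0\}$ to a map factoring through the contractible set $\pi(K)$.

**Lemma 2.1.** *Cut a PL 2-sphere $S$ into closed pieces along finitely many disjoint simple closed polygons. Let $f:S\to\mathbb R^3$ be continuous, and suppose that the image of each polygon has diameter at most $\eta$. Then*
$$w(f)\le\max_P w(f|_P)+\eta,$$
*where $P$ runs over the pieces.*

*Proof.* Take $r>\max_Pw(f|_P)$ and $\eta'>\eta$. For each piece choose a tree $Y_P$ and maps $\pi_P,\psi_P$ with $\|f|_P-\psi_P\pi_P\|_\infty<r$. Thicken the polygons to disjoint closed annuli $R$ with $\operatorname{diam}f(R)<\eta'$.

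Such an annulus has boundary circles $c\subset P$ and $c'\subset P'$ in two adjacent pieces. Join the subtrees $\pi_P(c)\subset Y_P$ and $\pi_{P'}(c')\subset Y_{P'}$ by a new edge. Let $Y_R$ be the union of these two subtrees and the edge. The adjacency graph of the pieces is a tree, so all the $Y_P$ and all the new edges together form a tree $Y$. Extend the maps $\psi_P$ linearly over the new edges to obtain $\psi:Y\to\mathbb R^3$.

Outside the interiors of the annuli, define $\pi$ using the maps $\pi_P$. Since $Y_R$ is an absolute retract, $\pi$ extends over $R$ with values in $Y_R$. For $z\in R$, the ball of radius $r+\eta'$ about $f(z)$ contains the $\psi$-images of both subtrees. By convexity it contains $\psi(Y_R)$. Hence $\|f-\psi\pi\|_\infty\le r+\eta'$. ∎

### 2.2. Spheres and knotted tubes

For $m\ge1$, consider the column of cubes
$$C_j=\left[0,\tfrac1m\right]^2\times\left[\tfrac{j-1}m,\tfrac jm\right]\quad(0\le j\le m+1),\qquad N=\bigcup_jC_j .$$
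For $1\le j\le m$, let $T_j\subset C_j$ be a thin PL tube around a trefoil-knotted arc joining the centres of the bottom and top faces. We require that $T_j$ meet $\partial C_j$ in two discs interior to these faces, and that consecutive tubes share an end disc. Then
$$T=T^{(m)}=T_1\cup\dots\cup T_m$$
is a ball in the interior of $N$.

Put $E_j=\overline{C_j\setminus T_j}$. In $S^3=\mathbb R^3\cup\{\infty\}$, the complement of $\operatorname{int}E_j$ is a solid torus whose core is a trefoil. The boundary $\mu_j$ of an end disc of $T_j$ is a meridian of this solid torus.

**Lemma 2.2.** *If a simple closed polygon $c\subset\partial E_j$ bounds an embedded PL disc in $M$, then $c$ is homologous in $\partial E_j$ to a multiple of $\mu_j$.*

*Proof.* Let $B\subset\mathbb R^3$ be a large cube with $c$ in its interior, and make the disc transverse to $\partial B$. Choose an intersection circle that is innermost on $\partial B$. Replace the subdisc it bounds by the innermost disc on $\partial B$, and push off $\partial B$. This reduces the number of intersection circles. Repeating, we obtain a spanning disc inside $B$. So $c$ is unknotted in $\mathbb R^3$.

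If the conclusion failed, $c$ would be a satellite of the trefoil with winding number $p\neq0$. By Seifert's formula [L, Chapter 6], its Alexander polynomial would be divisible by $t^{2p}-t^p+1$. This is impossible for the unknot. ∎

The next proposition is the main point. It is false for a straight tube.

**Proposition 2.3.** *Let $S\subset M$ be a PL 2-sphere. There are finitely many disjoint simple closed polygons in $S\setminus T$ such that:*

- *each polygon lies in some $C_j\cup C_{j+1}$;*
- *each closed piece into which they cut $S$ is contained in $N$ or is disjoint from $T$.*

*Proof.* Let $\Theta$ be the graph with two vertices, $v_{\rm in}$ and $v_{\rm out}$, joined by edges $e_0,\dots,e_m$. For $0\le j\le m$, let $A_j$ be the annulus $\overline{(C_j\cap C_{j+1})\setminus T}$. Define a PL map
$$u_0:M\setminus\bigcup_{j=1}^m\operatorname{int}E_j\longrightarrow\Theta$$
as follows. Send $T$ to $v_{\rm in}$ and $\overline{M\setminus N}$ to $v_{\rm out}$. Extend over each $A_j$ with values in $e_j$. Finally, extend over $C_0$ with values in $e_0$, and over $C_{m+1}$ with values in $e_m$.

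The map $u_0$ takes the torus $\partial E_j$ to the circle $e_{j-1}\cup e_j$, and it is constant on $\mu_j$. The first homology of the polyhedron $S\cap\partial E_j$ is generated by simple closed polygons. Each of them bounds a disc in $S$, so $u_0$ has degree zero on it by Lemma 2.2. Therefore $u_0|_{S\cap\partial E_j}$ lifts to the universal cover $\mathbb R$ of the circle. Extend the lift to a PL function on $S\cap E_j$ and project back to the circle.

Doing this for every $j$ gives a PL map $u:S\to\Theta$ that agrees with $u_0$ wherever both are defined. The preimage of the open edge $e_j$ lies in $(C_j\cup C_{j+1})\setminus T$.

Triangulate so that $u$ is simplicial, and choose a non-vertex point $y_j$ in each $e_j$. The preimages of these points form finitely many disjoint simple closed polygons. The points $y_j$ together separate $v_{\rm in}$ from $v_{\rm out}$. Hence no piece meets both $T$ and $M\setminus N$. ∎

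For $f\in C_c(M,\mathbb R^3)$, put
$$\eta_m(f)=\max_{0\le j\le m}\operatorname{diam}f(C_j\cup C_{j+1}).$$
By uniform continuity, $\eta_m(f)\to0$ as $m\to\infty$.

**Proposition 2.4.** *If $t\in G$ is supported in $T^{(m)}$, then every topologically embedded 2-sphere $S\subset M$ satisfies*
$$|w(f|_{tS})-w(f|_S)|\le2\eta_m(f).$$

*Proof.* Write $\eta=\eta_m(f)$, and note that $w(f|_{tS})=w(ft|_S)$. First let $S$ be PL, and cut it as in Proposition 2.3. The polygons are fixed by $t$, so their images under $ft$ have diameter at most $\eta$.

If a piece $P$ misses $T$, then $w(ft|_P)=w(f|_P)\le w(f|_S)$.

If $P\subset N$, then $tP\subset N$. Let $\rho$ be the horizontal projection of $N$ onto its axis. Then $ft|_P$ is within $\eta$ of $f\rho t|_P$, which factors through a segment. So $w(ft|_P)\le\eta$.

Lemma 2.1 now gives
$$w(ft|_S)\le w(f|_S)+2\eta.$$
By Bing's theorem [B], every embedding $S^2\to M$ is a uniform limit of embeddings with polyhedral image. By (1), the inequality therefore holds for all embedded spheres. Applying it to $t^{-1}$ and $tS$ gives the opposite inequality. ∎

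### 2.3. Proof of Theorem A(1)

For $f\in C_c(M,\mathbb R^3)$ and $g\in G$, define
$$\ell_f(g)=\sup_S\,|w(f|_{gS})-w(f|_S)|,$$
where $S$ runs over all embedded 2-spheres in $M$. Directly from the definition,
$$\ell_f(g^{-1})=\ell_f(g),\qquad \ell_f(gh)\le\ell_f(g)+\ell_f(h),\qquad \ell_f(hgh^{-1})=\ell_{fh}(g).$$
So the sets $\{\ell_f<\varepsilon\}$ form a subbase at $1$ for a group topology $\tau_w$.

*It is contained in the compact-open topology.* By (1), $\ell_f(g)\le\|fg-f\|_\infty$. The right side tends to $0$ as $g\to1$ in the compact-open topology.

*It is Hausdorff.* If $g\ne1$, choose a small sphere $S$ with $gS\cap S=\emptyset$. Choose $f$ that maps $S$ homeomorphically onto the unit sphere and vanishes on $gS$. Then $\ell_f(g)\ge1$.

*It is metrizable.* We have $|\ell_f-\ell_{f'}|\le2\|f-f'\|_\infty$, so countably many $f$ suffice to define $\tau_w$.

*It is strictly coarser.* The interior of $T^{(m)}$ is connected. So some $t_m\in G(\operatorname{int}T^{(m)})$ takes a point of $C_1$ to a point of $C_m$. For any given smooth structure, $t_m$ can be chosen to be a diffeomorphism. The sequence $(t_m)$ does not tend to $1$ in the compact-open topology. But $\ell_f(t_m)\le2\eta_m(f)\to0$ for every $f$, so $t_m\to1$ in $\tau_w$. ∎

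## 3. All other dimensions

Let $M$ be as in Theorem A, with $\dim M\ne3$. Suppose that $\tau$ is a Hausdorff group topology on $G$ strictly coarser than the compact-open topology. We derive a contradiction. The general plan, from arcs to cells of increasing dimension, also appears in [N2]. Our proof takes place in one chart and uses no results from that paper.

### 3.1. Negligible sets

Let $\mathcal N$ be the family of symmetric $\tau$-neighbourhoods of $1$. Each $V\in\mathcal N$ contains some $G_\varepsilon$.

Call a subset of $M$ *$V$-small* if it lies in an open set $O$ with $G(O)\subset V$. Call a compact set *negligible* if it is $V$-small for every $V\in\mathcal N$. It is enough that it be $V^k$-small for every $V$, with $k$ independent of $V$. We use the following observations freely.

- An element $g$ maps $V$-small sets to $gVg^{-1}$-small sets. In particular, $G$ preserves negligibility.
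- A disjoint union of $k$ compact $V$-small sets is $V^k$-small. So finite disjoint unions of negligible sets are negligible.
- Points are negligible.
- A negligible set $A$ has empty interior, because $G(\operatorname{int}A)\subset\bigcap\mathcal N=\{1\}$.

The first lemma is a standard commutator argument; compare [CG].

**Lemma 3.1.** *For non-empty open $B\subset M$, the set $\{g:gB\cap B\ne\emptyset\}$ is a $\tau$-neighbourhood of $1$.*

*Proof.* Take non-commuting $a,b\in G(B)$. The set $\{g:[gag^{-1},b]\ne1\}$ is $\tau$-open, contains $1$, and is contained in the given set. ∎

**Lemma 3.2.** *Every non-empty connected open set $\Omega\subset M$ contains distinct points $p,q$ that are joined in $\Omega$ by a $V$-small path for every $V\in\mathcal N$. If $\dim M\ge2$, every pair of points of $\Omega$ has this property.*

*Proof.* Since $\tau$ is strictly coarser, there are a compact set $K$ and an open set $U\supset K$ such that $\{g:gK\subset U\}$ is not a $\tau$-neighbourhood of $1$. For each $V$ choose $g_V\in V$ and $x_V\in K$ with $g_V(x_V)\notin U$. Let $p$ be a cluster point of the net $(x_V)$.

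For the first assertion we may translate and shrink $\Omega$, so assume $p\in\Omega\subset U$. Let $L\subset\Omega$ be a compact neighbourhood of $p$.

Let $V\in\mathcal N$ and let $B\subset L$ be a neighbourhood of $p$. Choose $V_1\in\mathcal N$ with $V_1^3\subset V$, and a connected $V_1$-small open set $B_1$ with $p\in B_1\subset B$. By Lemma 3.1 and the choice of $p$, there is $g\in V_1$ such that $gB_1$ meets both $B_1$ and $M\setminus U$. The connected open set $gB_1$ is $V$-small. So there is a $V$-small path in $L$ from $B$ to a point $q_{V,B}$ of the frontier of $L$. Let $q$ be a cluster point of the net $(q_{V,B})$. Then $q\ne p$.

Given $V$, again choose $V_1^3\subset V$. Take disjoint connected open neighbourhoods $B_p,B_q\subset\Omega$ of $p,q$ whose union is $V_1$-small. There is a $V_1$-small path in $L$ from $B_p$ to $B_q$. An element of $G(B_p\cup B_q)$ moves its endpoints to $p$ and $q$. The resulting path lies in $\Omega$ and is $V$-small.

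The second assertion follows from the 2-transitivity of $G(\Omega)$. ∎

If $\dim M=1$, take $\Omega$ to be an interval. Then $[p,q]$ is negligible, a contradiction. From now on, $\dim M=2$ or $4\le\dim M\le\infty$.

### 3.2. Cubes are negligible

Fix an open chart $X\subset M$ as follows. If $\dim M=n<\infty$, take $X=\mathbb R^n$. If $M$ is a $Q$-manifold, take
$$X=\mathbb R^n\times\prod_{i>n}[-2,2]\qquad\text{for some }n\ge4 .$$
For finite $k\le\dim M$, let $J^k=[0,1]^k\times\{0\}\subset X$, and write $J=J^1$.

We use flows of compactly supported vector fields on $X$. In the infinite-dimensional case, our fields have finitely many non-zero components and are Lipschitz for the metric $\sum2^{-i}|x_i-y_i|$. For $i>n$, their $i$-th component vanishes where $x_i=\pm2$. Their flows exist by the theory of ordinary differential equations with parameters.

The next lemma is the only place where $\dim M\ne3$ is used.

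**Lemma 3.3.** *The segment $J$ is negligible.*

*Proof.* Fix $V\in\mathcal N$ and $\varepsilon$ with $G_\varepsilon\subset V$. Choose $m\ge2$ and $k\ge n$, with $k=n$ in finite dimensions, so that the boxes
$$C_j=\left\{x\in X:\tfrac{j-1}m\le x_1\le\tfrac jm,\ \ |x_i|\le\tfrac1m\text{ for }2\le i\le k\right\}\qquad(1\le j\le m)$$
have diameter at most $\varepsilon$. Put $p_j=(j/m,0,0,\dots)$. Now choose $V_1\in\mathcal N$ with $V_1^{3m}\subset V$.

Take disjoint $V_1$-small initial and final subsegments of $[p_{j-1},p_j]$. By Lemma 3.2, their inner endpoints are joined by a $V_1$-small path in $\operatorname{int}C_j$. Smallness survives small perturbations. So we may take the path to be polygonal, with each vertex having finitely many non-zero coordinates, all in $(-2,2)$.

This path contains an arc that joins the two subsegments and meets them only at its ends. We thus obtain a polygonal arc $\gamma_j$ from $p_{j-1}$ to $p_j$ consisting of three consecutive $V_1$-small subarcs.

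For some finite $l\ge k$, the arc $\gamma_j$ is properly embedded in the $l$-cell
$$D_j=C_j\cap\{x_i=0\text{ for }i>l\}.$$
Here $l=2$ or $l\ge4$. The pair $(D_j,\gamma_j)$ is unknotted, by the Schoenflies theorem if $l=2$ and by Zeeman's theorem [Z] if $l\ge4$. So a homeomorphism of $D_j$ takes $\gamma_j$ to $[p_{j-1},p_j]$. Composing with the cone on the inverse of its boundary restriction, we may assume that it fixes $\partial D_j$.

Take the product of this homeomorphism with the identity in the remaining coordinates. The resulting maps of the boxes $C_j$ combine to give $h\in G_\varepsilon\subset V$ with $h(\gamma_1\cup\dots\cup\gamma_m)=J$.

Thus $J$ is a union of $3m$ consecutive $hV_1h^{-1}$-small segments. Let $[a,b]$ be one of them, with $a>0$. A flow in the negative $x_1$-direction, supported in an arbitrarily small neighbourhood of $[a,b]$, carries $[0,b]$ into $[0,a]$. Composing these maps gives an element of $hV_1^{3m-1}h^{-1}\subset V^3$ that carries $J$ into the first segment. That segment is $V^3$-small, so $J$ is $V^9$-small. ∎

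**Lemma 3.4.** *The cube $J^k$ is negligible for every finite $k\le\dim M$.*

*Proof.* Suppose that $J^k$ is negligible and $k<\dim M$. Write $J^{k+1}=J^k\times[0,1]$, with last coordinate $s=x_{k+1}$. Each slice $J^k\times\{s\}$ is a $G$-translate of $J^k$. The axis $\{0\}\times[0,1]$ is a $G$-translate of $J$. All these sets are therefore negligible.

Fix $V\in\mathcal N$. Choose $m$ so large that $V$ contains every homeomorphism supported in $\{x:|x_i|\le2\text{ for all }i\}$ that changes only $s$, and by at most $2/m$. Cut $J^{k+1}$ into the slabs $J^k\times[\frac{j-1}m,\frac jm]$. Let $P_0$ be the union of the even slabs and $P_1$ the union of the odd slabs.

The union of the middle slices of the slabs in $P_i$ is negligible, so it has a $V$-small neighbourhood. We can squeeze $P_i$ into this neighbourhood by changing only $s$, within slightly enlarged disjoint slabs. The squeezing map belongs to $V$. Hence $P_i$ has a $V^3$-small open neighbourhood $O_i$.

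Choose a Lipschitz function $\beta_i\ge0$ that equals $1$ on $P_i$ and has compact support in $O_i\cap\{|x_1|,\dots,|x_k|<2\}$. Let $g_i\in V^3$ be the time-$r$ map of the field
$$-\beta_i\cdot(x_1\partial_1+\dots+x_k\partial_k).$$
Both maps send $J^{k+1}$ into itself, preserve $s$, and do not increase the norm of $(x_1,\dots,x_k)$. On $P_i$, the map $g_i$ multiplies this vector by $e^{-r}$.

For large $r$, therefore, $g_0g_1\in V^6$ carries $J^{k+1}$ into a $V$-small neighbourhood of the axis. So $J^{k+1}$ is $V^{13}$-small. Induction from Lemma 3.3 completes the proof. ∎

### 3.3. Proof of Theorem A(2)

If $\dim M=n<\infty$, then $J^n$ is negligible and has non-empty interior. This is a contradiction.

Now let $M$ be a $Q$-manifold. Put
$$A=[-2,2]^{\mathbb N},\qquad A'=[-3,3]^n\times\prod_{i>n}[-2,2].$$
Let $\beta(x_1,\dots,x_n)\ge0$ be a non-zero Lipschitz function supported in $(-2,2)^n$. Let $h\neq1$ be the time-one map of $\beta\,\partial_1$. We show that $h\in V^{10}$ for every $V\in\mathcal N$, which contradicts the Hausdorff property.

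Fix $V$. Choose $\varepsilon$ with $G_\varepsilon\subset V$, and then $\delta\le\varepsilon$ as in (Q1). Choose $k\ge n$ so that the fibres of the projection of $A'$ onto its first $k$ coordinates have diameter less than $\delta$.

The cubes $[-2,2]^k\times\{0\}$ and $J^k$ are images of homotopic Z-embeddings. By (Q1) and Lemma 3.4, the first cube has a $V$-small open neighbourhood $O$.

The face $F=A\cap\{x_{k+1}=2\}$ is a Z-set. Multiplying all coordinates beyond the $k$-th by a sufficiently small positive number gives a Z-embedding of $F$ into $O$. The straight-line homotopy from the inclusion to this embedding has tracks of diameter less than $\delta$. By (Q1), an element of $V$ carries $F$ into $O$. Thus $F$ is $V^3$-small.

The set $A_+=A\cap\{x_{k+1}\ge-1\}$ can be pushed into any neighbourhood of $F$ by a homeomorphism that is supported in $A'$ and changes only $x_{k+1}$. Such a homeomorphism belongs to $V$. Hence $A_+$ is $V^5$-small. Likewise, $A_-=A\cap\{x_{k+1}\le1\}$ is $V^5$-small.

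Let $\chi$ be a Lipschitz function of $x_{k+1}$ that equals $0$ on $[-2,-1]$ and $1$ on $[1,2]$. Then $h$ is the product of the time-one maps of $\chi\beta\,\partial_1$ and $(1-\chi)\beta\,\partial_1$. These are supported in $A_+$ and $A_-$ respectively. Therefore $h\in V^{10}$. ∎

## 4. Automatic continuity

Let $M$ be a compact $Q$-manifold, so that $G$ is a Polish group. Let $W\subset G$ be a symmetric set with $G=\bigcup_{j\ge1}k_jW$ for some $k_j\in G$. We prove that $W^{40}$ is a neighbourhood of $1$. Since the exponent does not depend on $W$, this is the Steinhaus property. It implies automatic continuity by [RS, Proposition 2].

By the Baire category theorem, $\overline{W^2}$ contains some $G_\varepsilon$. Using (Q2) and splitting off sufficiently remote coordinates, write
$$M=P_0\times Q,\qquad \operatorname{diam}(\{p\}\times Q)\le\varepsilon\quad\text{for all }p\in P_0 .$$
Splitting one interval off this factor $Q$, write also $M=P\times[0,1]$. Fix a metric $d_P$ on $P$, let $\operatorname{pr}:M\to P$ be the projection, and set
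$$\|g\|=\sup_{z\in M}d_P(\operatorname{pr}gz,\operatorname{pr}z).$$
This function is continuous, symmetric and subadditive. For an open interval $I\subset(0,1)$, write $G[I]=G(P\times I)$.

Suppose that the intervals $I_j$ are disjoint, that $g_j\in G[I_j]$, and that $\|g_j\|\to0$. Then the infinite product $\prod g_j$ is a homeomorphism. Indeed, it is a bijection, and it is the uniform limit of its partial products because the lengths of the $I_j$ also tend to zero.

The first lemma adapts the diagonal argument of [RS, R, Ma].

**Lemma 4.1.** *There are an open interval $I$ and $\delta>0$ such that $[a,b]\in W^8$ whenever $a,b\in G[I]$ and $\|a\|,\|b\|\le\delta$.*

*Proof.* We first prove the following claim. Every open interval $I_*\subset(0,1)$ contains an open interval $I$ such that, for some $\delta>0$, each $a\in G[I]$ with $\|a\|\le\delta$ agrees on $P\times I$ with an element of $W^2\cap G[I_*]$.

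Choose disjoint open intervals $I_1,I_2,\dots$ in a compact subinterval of $I_*$. Let
$$H_j=\{a\in G[I_j]:\|a\|\le1/j\},$$
and let $H\subset G[I_*]$ be the set of products $\prod a_j$ with $a_j\in H_j$.

For some $j$, every element of $H_j$ is the $j$-th factor of an element of $H\cap k_jW$. Otherwise we could choose a counterexample $a_j$ for each $j$, and $\prod a_j$ would belong to no $k_jW$. For this $j$ and any $a\in H_j$, take $x,y\in H\cap k_jW$ whose $j$-th factors are $1$ and $a$. Then $x^{-1}y\in W^2$ agrees with $a$ on $P\times I_j$. This proves the claim.

Apply the claim to $(0,1)$ to obtain $I'$, and then to $I'$ to obtain $I$. Let $\delta$ be the smaller of the two constants. Given $a,b$ as in the lemma, choose $\tilde a\in W^2$ agreeing with $a$ on $P\times I'$. Choose $\tilde b\in W^2\cap G[I']$ agreeing with $b$ on $P\times I$. Comparing supports gives
$$[a,b]=[a,\tilde b]=[\tilde a,\tilde b]\in W^8. \qquad ∎$$

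Anderson's trick [An] writes a homeomorphism as a commutator by using infinitely many disjoint copies of it. It does not apply directly here, since copies on thinner and thinner slabs do not tend to the identity. We instead halve an isotopy repeatedly and arrange the pieces along a binary tree.

**Lemma 4.2.** *Let $I_0,I\subset(0,1)$ be open intervals with $\overline{I_0}\subset I$. Let $(h_t)_{0\le t\le1}$ be a path in $G[I_0]$ from $1$ to $g$, with $\|h_t\|\le\eta$ for all $t$. Then $g$ is a product of two commutators of elements of $G[I]$ of norm at most $6\eta$.*

*Proof.* Choose a compact interval $L\subset I$ with $\overline{I_0}$ in its interior. Choose homeomorphisms $s_0,s_1$ of $[0,1]$, compactly supported in $I$, such that $I_0$, $s_0L$ and $s_1L$ are disjoint subsets of $L$. Regard $s_0,s_1$ as elements of $G[I]$ of norm zero.

For finite binary words $v$, define $s_\emptyset=1$ and $s_{vi}=s_is_v$. The intervals $s_vI_0\subset L$ are pairwise disjoint.

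Let $D_\emptyset=[0,1]$, and let $D_{v0}$ and $D_{v1}$ be the left and right halves of $D_v$. If $D_v=[a,b]$, put $g_v=h_bh_a^{-1}$. Then
$$g_\emptyset=g,\qquad g_v=g_{v1}g_{v0},\qquad\|g_v\|\le2\eta .$$
Moreover, $\|g_v\|\to0$ as the length of $v$ tends to infinity. Hence the products
$$u=\prod_vs_vg_vs_v^{-1},\qquad u_i=\prod_vs_vg_{vi}s_v^{-1}\quad(i=0,1)$$
are elements of $G[I]$ of norm at most $2\eta$.

Multiplying slab by slab gives $u=u_1u_0$. Sorting the words by their last letter gives
$$u=g\,(s_1u_1s_1^{-1})(s_0u_0s_0^{-1}).$$
Therefore
$$g=u_1u_0\,(s_0u_0^{-1}s_0^{-1})(s_1u_1^{-1}s_1^{-1})=[u_1u_0u_1^{-1},\,u_1s_0u_1^{-1}]\,[u_1,s_1].$$
All four entries have norm at most $6\eta$. ∎

**Proof of Theorem B.** Take $I$ and $\delta$ from Lemma 4.1, and an open interval $I_0$ with $\overline{I_0}\subset I$.

Cover $Q=[0,1]^{\mathbb N}$ by $Y_1=\{x_1<2/3\}$ and $Y_2=\{x_1>1/3\}$. Each $\overline{Y_i}$ can be carried into any non-empty open subset of $Q$ by a homeomorphism of $Q$. Indeed, (Q1) moves the corresponding face, and hence a neighbourhood of it, into that open set. The set $\overline{Y_i}$ can be pushed into this neighbourhood along the first coordinate.

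Put $U_i=P_0\times Y_i$. It follows that some element of $G_\varepsilon$ carries $\overline{U_i}$ into $P\times I_0$. This is an open condition on the element, and $G_\varepsilon\subset\overline{W^2}$. So there is $b_i\in W^2$ with $b_i(\overline{U_i})\subset P\times I_0$.

By (Q3), every $g$ sufficiently close to $1$ is a product $g_1g_2$, where $b_ig_ib_i^{-1}$ is joined to $1$ by a path in $G[I_0]$ of elements of norm at most $\delta/6$. Lemmas 4.1 and 4.2 give $b_ig_ib_i^{-1}\in W^{16}$. Hence $g_i\in W^{20}$ and $g\in W^{40}$. ∎

## References

- [An] R. D. Anderson, *The algebraic simplicity of certain groups of homeomorphisms*, Amer. J. Math. 80 (1958), 955–963.
- [AC] R. D. Anderson and T. A. Chapman, *Extending homeomorphisms to Hilbert cube manifolds*, Pacific J. Math. 38 (1971), 281–293.
- [AS] R. D. Anderson and R. Schori, *Factors of infinite-dimensional manifolds*, Trans. Amer. Math. Soc. 142 (1969), 315–330.
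- [Ar] R. Arens, *Topologies for homeomorphism groups*, Amer. J. Math. 68 (1946), 593–610.
- [B] R. H. Bing, *Approximating surfaces with polyhedral ones*, Ann. of Math. 65 (1957), 456–483.
- [CG] X. Chang and P. Gartside, *Minimum topological group topologies*, J. Pure Appl. Algebra 221 (2017); arXiv:1510.07161.
- [Ch] T. A. Chapman, *Lectures on Hilbert Cube Manifolds*, CBMS 28, Amer. Math. Soc., 1976.
- [DM] D. Dikranjan and M. Megrelishvili, *Minimality conditions in topological groups*, in: Recent Progress in General Topology III, Atlantis Press, 2014.
- [FV] A. Fathi and Y. M. Visetti, *Deformation of open embeddings of Q-manifolds*, Trans. Amer. Math. Soc. 224 (1976), 427–435.
- [Ga] D. Gamarnik, *Minimality of the group Aut(C)*, Serdica 17 (1991), 197–201.
- [GG] P. Gartside and A. Glyn, *Autohomeomorphism groups*, Topology Appl. 129 (2003), 103–110.
- [L] W. B. R. Lickorish, *An Introduction to Knot Theory*, Springer, 1997.
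- [Ma] K. Mann, *Automatic continuity for homeomorphism groups and applications*, Geom. Topol. 20 (2016), 3033–3056.
- [vM] J. van Mill, *Homeomorphism groups of homogeneous compacta need not be minimal*, Topology Appl. 159 (2012), 2506–2509.
- [Mo] E. E. Moise, *Geometric Topology in Dimensions 2 and 3*, Springer, 1977.
- [N1] J. de la Nuez González, *The compact-open topology on the homeomorphism group of a surface without boundary is minimal*, arXiv:2210.17280.
- [N2] J. de la Nuez González, *The compact-open topology on the diffeomorphism or homeomorphism group of a smooth manifold without boundary is minimal in almost all dimensions*, arXiv:2303.11227.
- [R] C. Rosendal, *Automatic continuity in homeomorphism groups of compact 2-manifolds*, Israel J. Math. 166 (2008), 349–367.
- [RS] C. Rosendal and S. Solecki, *Automatic continuity of homomorphisms and fixed points on metric compacta*, Israel J. Math. 162 (2007), 349–371.
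- [U] V. V. Uspenskij, *The Roelcke compactification of groups of homeomorphisms*, Topology Appl. 111 (2001), 195–205; arXiv:math/0004140.
- [Z] E. C. Zeeman, *Unknotting combinatorial balls*, Ann. of Math. 78 (1963), 501–526.
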